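# RANDOM HYPERSURFACES OF LARGE DEGREE OVER GLOBAL FUNCTION FIELDS HAVE NO RATIONAL POINTS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that over every global function field, 100% of the hypersurfaces of degree $d$ in $\mathbb P^n$ have no rational point, provided that $d$ is large in terms of $n$. This establishes the function field form of a conjecture of Poonen and Voloch in these degrees, with no restriction on the characteristic or on the size of the constant field. As a consequence, a positive proportion of these hypersurfaces violate the Hasse principle.

## 1. INTRODUCTION

A *global function field* is the function field $K$ of a smooth, projective, geometrically integral curve $B$ over a finite field $\mathbb F_q$. For a divisor $D$ on $B$, we write $\mathcal L(D)\subset K$ for its Riemann–Roch space. Fix an integer $n\ge2$. For effective $D$, we let $S_d(D)$ be the finite set of forms of degree $d$ in $x_0,\dots,x_n$ with coefficients in $\mathcal L(D)$, and we write $X_F\subset\mathbb P^n_K$ for the zero scheme of a form $F$. If $K=\mathbb F_q(t)$ and $D=h\cdot\infty$, then the coefficients range over the polynomials of degree at most $h$.

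B. Poonen and J. F. Voloch conjectured that for $d>n+1$, the proportion of hypersurfaces with a rational point tends to zero as the bound on the coefficients grows (see [PV04, Conjecture 3.2]). They work over $\mathbb Q$, but the statement makes sense over any global field. The other half of their conjecture concerns $d\le n$. Apart from the case of cubic surfaces, that half was proved over $\mathbb Q$ by T. Browning, P. Le Boudec, and W. Sawin [BLS23]. For $d>n+1$, we know of no pair $(n,d)$ and no global field for which the statement had been proved. See [Bha13] for hyperelliptic curves over $\mathbb Q$ of genus tending to infinity, and see [SW95] for hypersurfaces in $\mathbb P^4$ that violate the Hasse principle if Lang's conjecture holds.

The difficulty lies in the points of large height. For curves over function fields, these are controlled by the finiteness theorem of P. Samuel [Sam66] and the height inequality of L. Szpiro [Szp81]. In higher dimension and characteristic zero, C. Mourougane used jets to show that the sections of a sufficiently general family of hypersurfaces of large degree are not Zariski dense [Mou12]. In positive characteristic, E. Riedl and M. Woolf showed that very general hypersurfaces of large degree contain no rational curves [RW16]. A statement about very general members of a family, however, gives no information over a finite constant field.

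Our first main theorem proves the conjecture over all global function fields in large degree.

**Theorem 1.1.** *For every $n\ge2$ there is an integer $d_0$ with the following property. Let $K$ be a global function field and let $d\ge d_0$. Then there is an $\varepsilon>0$ such that for all effective divisors $D$ we have*
$$\frac{\#\{F\in S_d(D):X_F(K)\neq\emptyset\}}{\#S_d(D)}=O\big(q^{-\varepsilon\deg D}\big).$$

The *height* $\operatorname{ht}(P)$ of a point $P\in\mathbb P^n(K)$ is the degree of the pull back of $\mathcal O(1)$ under the corresponding morphism $B\to\mathbb P^n$. Let $\rho_D(P)$ be the codimension, over $\mathbb F_q$, of the space of forms in $S_d(D)$ that vanish at $P$. A random form vanishes at $P$ with probability $q^{-\rho_D(P)}$. One always has $\rho_D(P)\le d\operatorname{ht}(P)+\deg D+1$. The second main theorem gives a bound in the other direction.

To state it, choose a separating element $t\in K$ and an integer $k$. Taylor expansion with respect to $t$ sends a form $F$ over $K$ to a form $\widehat F$ over $K[\tau]/(\tau^{k+1})$; see Section 2. We regard $\widehat F$ as a point of the affine space $\mathbb A_{d,k}$ of $(k+1)$-tuples of forms of degree $d$.

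**Theorem 1.2.** *For every $n\ge2$ there are integers $k,d_1$ and a real number $c>0$ such that for every prime $p$ and every $d\ge d_1$, there is a dense open subset $U\subset\mathbb A_{d,k}$ over $\overline{\mathbb F}_p$ with the following property. Let $K$ be a global function field of characteristic $p$ with separating element $t$. Let $D$ be an effective divisor and let $F\in S_d(D)$ satisfy $\widehat F\in U(\overline K)$. Then the following statements hold.*

(1) *The hypersurface $X_F$ is smooth and $X_F(K)$ is finite.*

(2) *Every $P\in X_F(K)$ satisfies $\rho_D(P)\ge c\,d\operatorname{ht}(P)-c'$, where $c'$ depends only on $K$, $t$, $n$, and $d$.*

**Corollary 1.3.** *Let $K$, $n$, and $d$ be as in Theorem 1.1. As $\deg D\to\infty$, a positive proportion of the forms $F\in S_d(D)$ define smooth hypersurfaces with a point over every completion of $K$. Among these, the proportion that violate the Hasse principle tends to $1$.*

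After fixing notation in the next section, we deduce Theorem 1.1 from Theorem 1.2 in Section 3.

In Section 4 we show that a negatively twisted line bundle is ample on a compactified jet space of a general hypersurface over a truncated polynomial ring. We follow the strategy of D. Brotbek's proof of the Kobayashi conjecture [Bro17], which is to check an open ampleness condition on one equation built from high powers of linear forms.

In Section 5 we use Frobenius to turn this ampleness into polynomial relations of controlled degree, and we prove Theorem 1.2. The main point is to solve these relations only modulo the equations of small height that vanish at $P$. This makes the resulting height bound proportional to $\rho_D(P)$, which is what the count in Section 3 needs. Corollary 1.3 is proved in Section 6.

Our integer $d_0$ is explicit, but far from the conjectured value $n+2$ (see Remark 5.2). The method says nothing about number fields, and it leaves the following question open.

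**Question 1.4.** *Does Theorem 1.1 hold with $d_0=n+2$?*

## 2. HEIGHTS AND JETS OVER FUNCTION FIELDS

This section collects standard facts. We write $g$ for the genus of $B$ and $p$ for the characteristic, and we set $N=\binom{n+d}{n}$. Unless stated otherwise, implied constants may depend on $K,t,n,d$, but never on $D$, $F$, or $P$.

A point of height $e$ is given by $n+1$ sections of one of the finitely many line bundles of degree $e$ on $B$. Hence
$$\#\{P\in\mathbb P^n(K):\operatorname{ht}(P)=e\}=O(q^{(n+1)e}).\tag{1}$$

We call a coherent sheaf on a curve *generically generated* if its global sections span its generic fiber.

**Lemma 2.1.** *For coherent sheaves on a smooth, projective, geometrically integral curve, the following hold.*

(1) *Every subsheaf of a trivial vector bundle has degree at most $0$.*

(2) *If $\mathcal G$ is generically generated, then $\deg\mathcal G\ge0$ and $h^0(\mathcal G)\le\deg\mathcal G+\operatorname{rk}\mathcal G$.*

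(3) *If $\mathcal G$ has a finite filtration with generically generated graded pieces, then every subsheaf of $\mathcal G$ has degree at most $\deg\mathcal G$.*

*Proof.* In (1), the determinant of the subsheaf has a nonzero map to $\mathcal O$. In (2), there is an injection $\mathcal O^{\operatorname{rk}\mathcal G}\to\mathcal G$, and its cokernel is a torsion sheaf of degree $\deg\mathcal G$. In (3), every quotient of $\mathcal G$ inherits such a filtration, so it has nonnegative degree by (2). □

As $K/\mathbb F_q(t)$ is separable, there is a unique homomorphism of $\mathbb F_q$-algebras
$$K\to K[\tau]/(\tau^{k+1}),\qquad f\mapsto\widehat f=\sum_{j=0}^k(\partial_jf)\tau^j,$$
with $\partial_0f=f$ and $\widehat t=t+\tau$. We apply it to forms coefficient by coefficient. If $Q>k$ is a power of $p$, then it sends $f^Q$ to $f^Q$.

**Lemma 2.2.** *There is an effective divisor $R$, depending only on $K,t,k$, such that for every effective divisor $D$, every $f\in\mathcal L(D)$, and every $j\le k$, we have $\partial_jf\in\mathcal L((k+1)D+R)$.*

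*Proof.* Let $v$ be a place, with local ring $\mathcal O_v$ and uniformiser $\varpi$. The curve $B$ is covered by the spectra of two finitely generated algebras. By looking at their generators, we find integers $c_v\ge0$, almost all zero, such that $f\mapsto\widehat f$ maps $\mathcal O_v$ into the ring $R_v=\mathcal O_v[\varpi^{-c_v}\tau]$. Here we use that an element of $R_v$ is a unit as soon as its constant term is.

Write $\widehat\varpi=\varpi+\nu$, with $\nu\in R_v$ and $\nu^{k+1}=0$. For $a\ge1$, the binomial series gives $\widehat\varpi^{-a}\in\varpi^{-a-k}R_v$, and we have $a+k\le(k+1)a$. We may therefore take $R=\sum_vkc_v\cdot v$. □

Let $\kappa$ be an algebraically closed field, and let $\Phi=\sum_{j=0}^k\tau^j\Phi_j\in\mathbb A_{d,k}(\kappa)$. Take variables $x=(x_1,\dots,x_n)$ and $u=(u_{ij})$, with $1\le i\le n$ and $1\le j\le k$. Define $\sigma_0,\dots,\sigma_k\in\kappa[x,u]$ by
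$$\Phi\Big(1,\ x_1+\sum_ju_{1j}\tau^j,\ \dots,\ x_n+\sum_ju_{nj}\tau^j\Big)\equiv\sum_{j=0}^k\sigma_j\tau^j\pmod{\tau^{k+1}}.$$
We have $\deg_x\sigma_j\le d$ and $\deg_u\sigma_j\le k$. The coefficients of $\sigma_j$ are integer linear combinations of those of $\Phi$. The *jet scheme* $J_\Phi\subset\mathbb A^{n(k+1)}$ is given by $\sigma_0=\dots=\sigma_k=0$.

The polynomial $\sigma_j$ does not involve $u_{il}$ for $l>j$, and we have $\partial\sigma_j/\partial u_{ij}=\partial\sigma_0/\partial x_i$. Hence, if $\Phi_0$ defines a smooth hypersurface, then the differentials of $\sigma_0,\dots,\sigma_k$ are linearly independent at every point of $J_\Phi$.

A point $P=(1:P_1:\dots:P_n)\in X_F(K)$ gives the point $\xi_P=(P_i,\partial_jP_i)_{i,j}$ of $J_{\widehat F}$.

## 3. PROOF OF THE FIRST MAIN THEOREM

In this section we assume Theorem 1.2. Set $h=\deg D$, and let $Q$ be the smallest power of $p$ that exceeds $k$. The proof of the following lemma uses the decoupling trick of [Poo04].

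**Lemma 3.1.** *Let $U\subset\mathbb A_{d,k}$ be a dense open subset. The proportion of $F\in S_d(D)$ with $\widehat F\notin U(\overline K)$ is $O(q^{-h/Q})$.*

*Proof.* Let $\Theta$ be a nonzero polynomial that vanishes outside $U$, and let $(t)_\infty$ be the polar divisor of $t$. A curve over a finite field has divisors of every degree, so we may choose a divisor $D_1$ of degree $\lfloor(h-k\deg(t)_\infty-g)/Q\rfloor$. By Riemann–Roch there is a nonzero $\varphi\in\mathcal L(D-QD_1-k(t)_\infty)$.

Choose $F_0\in S_d(D)$ and elements $\lambda_{j,I}\in\mathcal L(D_1)$ uniformly and independently, where $0\le j\le k$ and $x^I$ runs over the monomials of degree $d$. Then
$$F=F_0+\varphi\sum_{j,I}t^j\lambda_{j,I}^Qx^I$$
is uniformly distributed in $S_d(D)$, and we have
$$\widehat F=\widehat F_0+\sum_{j,I}\lambda_{j,I}^Q\,\widehat\varphi\,(t+\tau)^jx^I.$$
The elements $\widehat\varphi(t+\tau)^j$ form a $K$-basis of $K[\tau]/(\tau^{k+1})$. For fixed $F_0$, the value $\Theta(\widehat F)$ is therefore a nonzero polynomial of degree $\deg\Theta$ in the $\lambda_{j,I}^Q$. By the Schwartz–Zippel lemma, it vanishes with probability at most $\deg\Theta/\#\mathcal L(D_1)=O(q^{-h/Q})$. □

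*Proof of Theorem 1.1.* Take $d_0\ge\max(3,d_1,(2n+4)/c)$, and let $\Sigma\subset\mathbb P^n(K)$ be the set of points that satisfy the inequality in part (2) of Theorem 1.2.

Every point $P$ has a nonzero coordinate, say the $i$-th. Evaluating the forms $ax_i^d$ at $P$ shows that $\rho_D(P)\ge\dim\mathcal L(D)\ge h+1-g$. Averaging the two lower bounds gives
$$\rho_D(P)\ge h/2+(n+2)\operatorname{ht}(P)-O(1)\qquad\text{for all }P\in\Sigma.$$

If $X_F(K)$ is not empty, then $\widehat F\notin U(\overline K)$ or $F$ vanishes at a point of $\Sigma$. By Lemma 3.1, the first event has probability $O(q^{-h/Q})$. By (1), the second has probability at most
$$\sum_{P\in\Sigma}q^{-\rho_D(P)}=O\Big(q^{-h/2}\sum_{e\ge0}q^{-e}\Big)=O(q^{-h/2}).$$
The theorem follows with $\varepsilon=1/Q$. □

## 4. A VARIANT OF BROTBEK'S CONSTRUCTION

For the rest of the paper we set
$$m=3n-2,\qquad k=2(2n-1)(m+1),\qquad b=8k(k+1)+2.$$
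We assume $d\ge8k$ and write
$$d=e+2k+2+rm\qquad\text{with}\quad k\le e<k+m.$$
Then we have $2k\le d-rm\le4k$ and $r\ge d/(2m)$.

Until Proposition 4.5 we work over $\kappa=\overline{\mathbb F}_p$. Set $T=\kappa[\tau]/(\tau^{k+1})$, and let $T_a$ be the $\kappa$-vector space of forms of degree $a$ in $x_0,\dots,x_n$ over $T$.

In place of the jet tower used in [Bro17], we compactify jets inside a Hilbert scheme (cf. [Bér17]). This works in every characteristic. For other results on jets in arbitrary characteristic, see [Cad26].

Let $\mathcal P_a$ be the tensor product of $T$ with the bundle of principal parts of order $k$ of $\mathcal O(a)$ on $\mathbb P^n$. Its fiber at a point $x$ is $T\otimes\mathcal O(a)/\mathfrak m_x^{k+1}\mathcal O(a)$. The bundle $\mathcal P_0$ is a sheaf of algebras, and $\mathcal P_a$ is an invertible module over it. Moreover, $\mathcal P_a$ has a filtration with graded pieces $T\otimes\operatorname{Sym}^i\Omega^1\otimes\mathcal O(a)$ for $0\le i\le k$, and it is generated by $T_a$ if $a\ge k$.

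Consider the relative Hilbert scheme of subschemes of length $k+1$ of $\operatorname{Spec}\mathcal P_0\to\mathbb P^n$. The graph of a $T$-valued point of $\mathbb P^n$ is such a subscheme. Let $H$ be the closure of the set of these graphs, with its reduced structure. It is a projective variety of dimension $n(k+1)$, with a morphism $\pi\colon H\to\mathbb P^n$. We also write $\mathcal O(a)$ for $\pi^*\mathcal O(a)$.

Let $E_a$ be the tautological quotient of $\pi^*\mathcal P_a$. It has rank $k+1$, and its fiber at $\xi\in H$ is $H^0(\xi,\mathcal O(a))$. Submodules of $\mathcal P_a$ correspond to ideals of $\mathcal P_0$, so this quotient determines the subscheme, also in families. It follows that $E_{4k}$ and $\pi$ embed $H$ in the product of a Grassmannian of quotients of $T_{4k}$ with $\mathbb P^n$. The Plücker and Segre embeddings then show that
$$\mathcal A=\det E_{4k}\otimes\mathcal O(1)$$
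is very ample.

Every $\Phi\in T_d=\mathbb A_{d,k}(\kappa)$ gives a section of $E_d$. We denote its zero scheme by $H_\Phi\subset H$.

**Lemma 4.1.** *Let $C\to H$ be a morphism from a smooth projective curve, and let $\eta$ be the degree of $\mathcal O(1)$ on $C$. Then on $C$ we have $\deg E_a=\deg E_0+(k+1)a\eta$.*

*Proof.* The universal subscheme over $C$ is a nilpotent thickening of $C$. Filter $E_0$ and $E_a$ by the powers of its nilradical. The graded pieces of $E_a$ are those of $E_0$ tensored with $\mathcal O(a)$, and their ranks add up to $k+1$. □

The Grassmannian of lines in $\mathbb P^n$ has dimension $2n-2$. By cutting down one dimension at a time, we can choose pairs $(y_j,z_j)$ of independent linear forms, for $1\le j\le2n-1$, such that the sections $y_j\wedge z_j$ of the Plücker bundle have no common zero. We fix such pairs.

**Lemma 4.2.** *Let $C$ be a smooth projective curve and $x\colon C\to\mathbb P^n$ a morphism with $\eta=\deg x^*\mathcal O(1)>0$. Then for some $j$, the product $y_jz_j$ is not identically zero on $C$ and the rational function $y_j/z_j$ on $C$ has degree at least $\eta/n$.*

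*Proof.* View $x$ as a vector over $\kappa(C)$, and consider the linear forms $L_j=z_j(x)y_j-y_j(x)z_j$. By the choice of the pairs, their common kernel is the line spanned by $x$. Hence $x$ is proportional to the wedge product of $n$ of them, and $\eta$ is at most the sum of the heights of these $n$ forms.

If $y_j(x)z_j(x)\neq0$, then the height of $L_j$ is the degree of $y_j/z_j$. Otherwise $L_j$ is zero or has height zero. The lemma follows. □

For $1\le j\le2n-1$ and $0\le l\le m$, choose $a_{jl}\in T_e$ and set
$$\Phi_{jl}=a_{jl}\,(y_jz_j)^{k+1}\,y_j^{rl}z_j^{r(m-l)},\qquad\Phi^*=\sum_{j,l}\Phi_{jl}\in T_d.$$
For $\xi\in H$, let $I(\xi)$ be the set of those $j$ for which $y_jz_j$ does not vanish at $\pi(\xi)$.

**Lemma 4.3.** *For a general choice of the $a_{jl}$, the following holds at every $\xi\in H$. The space of linear relations among the restrictions $\Phi_{jl}|_\xi$, with $j\in I(\xi)$ and $0\le l\le m$, has dimension at most $2n-1$.*

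*Proof.* Fix $\xi$, and let $w\le k/2$ be the number of these restrictions. They are the columns of a $(k+1)\times w$ matrix. We have $e\ge k$, and $y_jz_j$ is invertible on $\xi$ for $j\in I(\xi)$. Hence the linear map that sends $(a_{jl})$ to this matrix is surjective.

The set of matrices whose kernel has dimension at least $2n$ is empty, or it has codimension
$$2n(k+1-w+2n)>n(k+1)=\dim H.$$
The constructible set of bad pairs $((a_{jl}),\xi)$ therefore does not dominate the space of all $(a_{jl})$. □

We fix $a_{jl}$ as in Lemma 4.3.

**Proposition 4.4.** *The line bundle $\mathcal A^2\otimes\mathcal O(-r)$ is ample on $H_{\Phi^*}$.*

*Proof.* This bundle is the tensor product of the ample bundle $\mathcal A\otimes\mathcal O(1)$ with $\det E_{4k}\otimes\mathcal O(-r)$, so it suffices to show that the latter is nef. Let $C\to H_{\Phi^*}$ be a morphism from a smooth projective curve. We pull all sheaves back to $C$ and set $\eta=\deg\mathcal O(1)$. We have to show $\deg E_{4k}\ge r\eta$. Since $E_{4k}$ is globally generated, we may assume $\eta>0$.

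Let $I$ be the set of those $j$ for which $y_jz_j$ is not identically zero on $C$. In a local trivialisation, the image of a linear form $y$ in $\mathcal P_0$ is $\bar y+\nu$, where $\bar y$ is its pull back to $C$ and $\nu^{k+1}=0$. For $a\ge0$, the image of $y^{k+1+a}$ is thus divisible by $\bar y^{a+1}$.

This has two consequences. For $j\notin I$, the section $\Phi_{jl}$ of $E_d$ is zero. For $j\in I$, it is divisible by the nonzero section $\varphi_{jl}=\bar y_j^{rl}\bar z_j^{r(m-l)}$ of $\mathcal O(rm)$. The quotients $\Phi_{jl}/\varphi_{jl}$ define a map
$$\psi\colon\bigoplus_{j\in I}\mathcal O_C^{m+1}\longrightarrow E_d\otimes\mathcal O(-rm).$$
Let $M$ be its kernel. By Lemma 4.3, it has rank at most $2n-1$. As $\Phi^*$ vanishes in $E_d$, the generic fiber of $M$ contains the vector $(\varphi_{jl})_{j,l}$.

The target of $\psi$ is a quotient of $\mathcal P_d\otimes\mathcal O(-rm)$. The graded pieces of this bundle are globally generated, because $\Omega^1_{\mathbb P^n}(2)$ is globally generated and $d-rm\ge2k$. Lemmas 2.1 and 4.1 now give
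$$-\deg M=\deg(\operatorname{im}\psi)\le\deg\big(E_d\otimes\mathcal O(-rm)\big)=\deg E_{d-rm}\le\deg E_{4k}.\tag{2}$$

Take $j$ as in Lemma 4.2. The function $f=(y_j/z_j)^r$ defines a morphism $C\to\mathbb P^1$ of degree at least $r\eta/n$. The monomials of degree $m$ on $\mathbb P^1$ and their linear syzygies give an exact sequence
$$0\to f^*\mathcal O_{\mathbb P^1}(-m)\to\mathcal O_C^{m+1}\to f^*\mathcal O_{\mathbb P^1}(1)^{m}\to0,$$
in which the first term is generically spanned by $(\varphi_{jl})_l$.

Let $M'\subset\mathcal O_C^{m+1}$ be the saturation of the projection of $M$ to the $j$-th summand. The kernel of this projection is a subsheaf of a trivial bundle, so $\deg M\le\deg M'$. The bundle $M'$ contains $f^*\mathcal O_{\mathbb P^1}(-m)$, and the quotient is a subsheaf of $f^*\mathcal O_{\mathbb P^1}(1)^m$ of rank at most $2n-2$. We obtain
$$\deg M\le\deg M'\le(2n-2-m)\deg f=-n\deg f\le-r\eta.$$
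Together with (2), this proves the proposition. □

**Proposition 4.5.** *There is a dense open subset $U\subset\mathbb A_{d,k}$ over $\overline{\mathbb F}_p$, stable under permutations of $x_0,\dots,x_n$, such that the following hold for every algebraically closed field $\kappa\supset\overline{\mathbb F}_p$ and every $\Phi\in U(\kappa)$.*

(1) *The form $\Phi_0$ defines a smooth hypersurface.*

(2) *For every $\xi\in J_\Phi(\kappa)$, there are an integer $\ell\ge1$ and polynomials $W_0,\dots,W_n\in\kappa[x,u]$ of total degree at most $\ell b$, with $W_0(\xi)\neq0$ and*
$$x_i^{\ell r}W_0-W_i\in(\sigma_0,\dots,\sigma_k)\qquad(1\le i\le n).$$

*Proof.* The schemes $H_\Phi$ are the fibers of a proper morphism to $\mathbb A_{d,k}$. For a proper morphism of noetherian schemes, a line bundle that is ample on one fiber is ample on all fibers over a neighbourhood (see [Gro61, Théorème 4.7.1]). By Proposition 4.4, the bundle $\mathcal A^2\otimes\mathcal O(-r)$ is therefore ample on $H_\Phi$ for all $\Phi$ in a dense open set. We intersect this set with the dense open set given by (1), and then with the images of the result under all permutations. This defines $U$.

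Sending a jet to its graph gives a morphism $\mathbb A^{n(k+1)}\to H$. On $\mathbb A^{n(k+1)}$ we trivialise $\mathcal O(1)$ by $x_0$, and $E_a$ by the basis $\tau^jx_0^a$. The preimage of $H_\Phi$ is then $J_\Phi$. Elements of $T_{4k}$ become vectors of polynomials of degree at most $4k$. Hence the coordinates of our embedding by $\mathcal A$ become polynomials of degree at most $4k(k+1)+1=b/2$.

For large $\ell$, there is a section $\omega$ of $\mathcal A^{2\ell}\otimes\mathcal O(-\ell r)$ on $H_\Phi$ that does not vanish at $\xi$. Also for large $\ell$, every section of $\mathcal A^{2\ell}$ on $H_\Phi$ is a form of degree $2\ell$ in the coordinates of the embedding. Applying this to $x_i^{\ell r}\omega$ for $0\le i\le n$ yields the polynomials $W_i$. □

## 5. PROOF OF THE SECOND MAIN THEOREM

We keep the notation of Section 4 and set
$$\beta=2m(k+3)b,\qquad\mu=k(k+1)+\beta,\qquad d_1=2(k+1)\mu.$$
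These integers depend only on $n$. We assume $d\ge d_1$, so in particular $d\ge\beta\ge8k$. We set $\delta=(k+3)d$, and we let $U$ be as in Proposition 4.5.

### 5.1. Relations of bounded degree.

Proposition 4.5 gives no control over $\ell$, nor over the degrees of the coefficients of the $\sigma_j$. We remove both defects by extracting a Frobenius component. This is an explicit form of the use of the Frobenius trace in global generation theorems (see [Kee08]), with the multiplier from Fedder's criterion [Fed83].

**Proposition 5.1.** *Let $\kappa\supset\overline{\mathbb F}_p$ be algebraically closed, and let $\Phi\in U(\kappa)$ and $\xi\in J_\Phi(\kappa)$. Then there are polynomials $G_0,\dots,G_n$ and $A_{ij}$ in $\kappa[x,u]$, with $G_0(\xi)\neq0$, such that*
$$x_i^\delta G_0-G_i-\sum_{j=0}^kA_{ij}\sigma_j=0\qquad(1\le i\le n)\tag{3}$$
*and such that, for all indices,*
$$\deg_xG_i\le\delta-d,\qquad\deg_xA_{ij}\le2\delta-d,\qquad\deg_uG_i\le\mu,\qquad\deg_uA_{ij}\le\mu.\tag{4}$$

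*Proof.* Take $\ell$ and $W_i$ as in Proposition 4.5, and write $x_i^{\ell r}W_0-W_i=\sum_jV_{ij}\sigma_j$. Let $Q$ be a power of $p$ that exceeds $\ell r$ and the total degrees of all the $V_{ij}$. Write $Q\delta=w\ell r+w_0$ with $0\le w_0<\ell r$. From $r\ge d/(2m)$ we find $w\ell b\le Q\beta$.

Factoring a difference of $w$-th powers gives
$$x_i^{Q\delta}W_0^w-x_i^{w_0}W_i^w=\sum_jZ_{ij}\sigma_j,\qquad Z_{ij}=x_i^{w_0}V_{ij}\sum_{a=0}^{w-1}(x_i^{\ell r}W_0)^aW_i^{w-1-a}.\tag{5}$$
The polynomials $W_0^w$ and $x_i^{w_0}W_i^w$ have total degree less than $Q(\beta+1)$. We also have $\deg_xZ_{ij}<Q(\delta+\beta+1)$ and $\deg_uZ_{ij}<Q(\beta+1)$.

Let $Y$ be the tuple of variables $(x,u)$, translated so that $\xi$ is the origin. Every $f\in\kappa[x,u]$ can be written uniquely as
$$f=\sum_\alpha Y^\alpha\,\mathcal C_\alpha(f)^Q,$$
where $\alpha$ runs over the multi-indices with all entries less than $Q$. Each map $\mathcal C_\alpha$ is additive and satisfies $\mathcal C_\alpha(f_1^Qf_2)=f_1\mathcal C_\alpha(f_2)$. The degrees of $\mathcal C_\alpha(f)$ in $x$ and in $u$ are at most those of $f$ divided by $Q$.

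Set $\theta=(\sigma_0\cdots\sigma_k)^{Q-1}$. The $\sigma_j$ are part of a regular system of parameters at $\xi$, and $W_0$ is a unit there. Hence $\theta W_0^w$ does not lie in the ideal generated by the $Q$-th powers of the elements of the maximal ideal of $\xi$. We can therefore choose $\alpha$ such that $\mathcal C_\alpha(\theta W_0^w)$ does not vanish at $\xi$. Define
$$G_0=\mathcal C_\alpha(\theta W_0^w),\qquad G_i=\mathcal C_\alpha(\theta x_i^{w_0}W_i^w),\qquad A_{ij}=\mathcal C_\alpha\big(Z_{ij}\,\theta/\sigma_j^{Q-1}\big).$$

Multiplying (5) by $\theta$ and applying $\mathcal C_\alpha$ gives (3). We have $\deg_x\theta\le Q(k+1)d$ and $\deg_u\theta\le Qk(k+1)$. It follows that
$$\deg_xG_i\le(k+1)d+\beta,\qquad\deg_xA_{ij}\le(k+1)d+\delta+\beta,$$
and that all degrees in $u$ are at most $\mu$. Since $\beta\le d$, this proves (4). □

### 5.2. From relations to heights.

*Proof of Theorem 1.2.* Smoothness of $X_F$ is part (1) of Proposition 4.5. Set $h=\deg D$. We have $\rho_D(P)\le N(h+1)$ for all $P$, so the finiteness of $X_F(K)$ follows from statement (2) and the count (1). It remains to prove statement (2).

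Let $P\in X_F(K)$. After permuting the coordinates, we may assume $P=(1:P_1:\dots:P_n)$. Let $\Delta$ be the smallest effective divisor with $P_1,\dots,P_n\in\mathcal L(\Delta)$, so that $\deg\Delta=\operatorname{ht}(P)$. With $R$ as in Lemma 2.2, set
$$D'=(k+1)D+R,\qquad\Delta'=(k+1)\Delta+R.$$
Let $\sigma_0,\dots,\sigma_k$ be the equations of $J_{\widehat F}$. Their coefficients lie in $\mathcal L(D')$, and the $u$-coordinates of the point $\xi=\xi_P$ lie in $\mathcal L(\Delta')$.

We first attach a vector bundle to the equations of small height that vanish at $P$. Set $N'=\binom{n+2\delta}{n}$, and identify $K^{N'}$ with the space of polynomials in $x$ of degree at most $2\delta$. Let $V=\mathcal L(D)^{N'}$, let $V_0\subset V$ be the subspace of polynomials that vanish at $P$, and set $\rho'=\dim_{\mathbb F_q}V/V_0$. Let $\mathcal I\subset\mathcal O_B^{N'}$ be the saturated subsheaf whose generic fiber is the $K$-span of $V_0$. The quotient $\mathcal Q=\mathcal O_B^{N'}/\mathcal I$ is a globally generated vector bundle.

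The sheaf $\mathcal I(D)$ is generically generated by $V_0\subset H^0(\mathcal I(D))$. By Lemma 2.1, we have $\dim V_0\le\deg\mathcal I+(h+1)\operatorname{rk}\mathcal I$. Since $\dim V\ge N'(h+1-g)$, we find
$$\rho'\ge\deg\mathcal Q+(h+1)\operatorname{rk}\mathcal Q-gN'.$$
As $\deg\mathcal Q\ge0$, this implies
$$\deg\mathcal Q(D')\le(k+1)\rho'+O(1).\tag{6}$$

We next compare $\rho'$ with $\rho_D(P)$. These are the dimensions of the spaces of values at $P$ of the polynomials with coefficients in $\mathcal L(D)$ of degree at most $2\delta$ and at most $d$, respectively. Set $d'=\lfloor d/n\rfloor\ge d/(2n)$. Every monomial of degree at most $2\delta$ is the product of a monomial of degree at most $d$ and a monomial $x^{d'\gamma}$ with $0\le\gamma_i\le2\delta/d'\le4n(k+3)$. The first space of values is thus contained in the sum of the multiples of the second by the elements $P^{d'\gamma}$, and we get
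$$\rho'\le\big(4n(k+3)+1\big)^n\rho_D(P).\tag{7}$$

We now solve the relations (3) modulo $\mathcal I$. Let $\mathcal S$ be the trivial vector bundle on $B$ whose sections are the tuples $(G_i,A_{ij})$ of polynomials with coefficients in $\mathcal O_B$ that satisfy the degree bounds (4). For such a tuple, each of the $n$ left-hand sides of (3) has coefficients in $\mathcal O_B(D')$, degree at most $2\delta$ in $x$, and degree at most $\mu+k$ in $u$. Take the coefficient of each monomial in $u$ and reduce it modulo $\mathcal I(D')$. This defines a map
$$\Psi\colon\mathcal S\to\mathcal Q(D')^{\oplus s},\qquad s=n\binom{nk+\mu+k}{nk}.$$
Note that $s$ depends only on $n$. Let $\mathcal K$ be the kernel of $\Psi$. The target of $\Psi$ is generically generated, so Lemma 2.1 yields
$$\deg\mathcal K=-\deg(\operatorname{im}\Psi)\ge-s\deg\mathcal Q(D').\tag{8}$$

Let $\operatorname{ev}$ be the map from $\mathcal K$ to the constant sheaf $K$ that sends a tuple to $G_0(\xi)$. The relations (3) are $K$-linear equations in the coefficients of the tuple. By Proposition 5.1, they have a solution over $\overline K$ with $G_0(\xi)\neq0$. They therefore have such a solution over $K$, so $\operatorname{ev}$ is nonzero. Its kernel is a subsheaf of $\mathcal S$, so its image has degree at least $\deg\mathcal K$.

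On the other hand, all polynomials in $\mathcal I$ vanish at $P$, and all $\sigma_j$ vanish at $\xi$. With $P_0=1$, every local section of $\mathcal K$ thus satisfies
$$P_i^\delta\,G_0(\xi)=G_i(\xi)\qquad(0\le i\le n).$$
By (4), the right-hand sides are local sections of $\mathcal O_B((\delta-d)\Delta+\mu\Delta')$. At every place, one of the elements $P_i^\delta$ generates $\mathcal O_B(\delta\Delta)$. The image of $\operatorname{ev}$ is therefore contained in $\mathcal O_B(-d\Delta+\mu\Delta')$, which gives
$$\deg\mathcal K\le-\big(d-(k+1)\mu\big)\operatorname{ht}(P)+\mu\deg R\le-\tfrac d2\operatorname{ht}(P)+O(1).\tag{9}$$

Combining (6), (7), (8), and (9), we obtain $\rho_D(P)\ge c\,d\operatorname{ht}(P)-O(1)$, with
$$c^{-1}=2s(k+1)\big(4n(k+3)+1\big)^n.$$
This constant depends only on $n$, as required. □

*Remark* 5.2. With absolute implied constants, we have $k=O(n^2)$ and $\mu=O(n^7)$. Hence Theorem 1.2 holds with $d_1=O(n^9)$, and Theorem 1.1 holds with $\log d_0=O(n^3\log n)$.

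*Example* 5.3. The set $U$ in Theorem 1.2 cannot be defined by a condition on $\Phi_0$ alone. Indeed, every dense open set of forms contains a form $F$ over some finite field $\mathbb F_q$. After enlarging $\mathbb F_q$, there is a nonconstant morphism from some curve $B$ to the hypersurface that $F$ defines. Its compositions with the powers of the Frobenius endomorphism of $B$ are points of unbounded height over $K=\mathbb F_q(B)$.

## 6. FAILURE OF THE HASSE PRINCIPLE

Over $\mathbb Q$, a positive proportion of hypersurfaces is everywhere locally soluble by [PV04, Theorem 3.6]. The argument rests on Ekedahl's sieve [Eke91]. We include its function field version for completeness. As before, we set $h=\deg D$.

**Lemma 6.1.** *Let $Y\subset\mathbb A^N$ be a closed subset over $\mathbb F_q$ of codimension at least $2$. The proportion of $a\in\mathcal L(D)^N$ that reduce into $Y$ at some place of degree greater than $h$ is $O(q^{-h})$, where the implied constant may depend on $Y$.*

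*Proof.* Such a place is not in the support of $D$, and $\mathcal L(D)$ injects into its residue field. We use induction on $N$. For $N\le1$, the set $Y$ is empty.

Consider the projection to $\mathbb A^{N-1}$. The image of $Y$ lies in the zero set of a nonzero polynomial $f$. The closed set $Y'$ of points whose entire fiber lies in $Y$ has codimension at least $2$.

Write $a=(a',a_N)$. By the Schwartz–Zippel lemma and the induction hypothesis, we may discard those $a'$ that satisfy $f(a')=0$ or that reduce into $Y'$ at a place of degree greater than $h$. For each remaining $a'$, the function $f(a')$ vanishes at no more than $\deg f$ places of degree greater than $h$. At each of these, only $O(1)$ values of $a_N$ make $a$ reduce into $Y$. □

*Proof of Corollary 1.3.* Let $Y\subset\mathbb A^N$ be the cone of forms that are zero or geometrically reducible. The products of forms of degrees $a$ and $d-a$ make up a closed set of dimension $\binom{n+a}{n}+\binom{n+d-a}{n}-1$. For $0<a<d$, this is largest at $a=1$. Hence $Y$ has codimension at least $d-1\ge2$.

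For each place $v$, identify the fiber of $\mathcal O_B(D)$ at $v$ with the residue field, and use this to reduce forms modulo $v$. By the Lang–Weil estimates [LW54], there is a $\nu_0$ such that for $\deg v>\nu_0$, every form outside $Y$ has a smooth zero over the residue field. Such a zero lifts to the completion by Hensel's lemma.

For $\nu>\nu_0$, impose the following conditions on $F$.

(a) At every place of degree at most $\nu_0$, the form $F$ reduces to $x_0^{d-1}x_1$, which has a smooth zero.

(b) At every place with $\nu_0<\deg v\le\nu$, the reduction of $F$ lies outside $Y$.

For large $h$, the reductions at these finitely many places are independent and uniformly distributed, by Riemann–Roch. A uniformly random form modulo $v$ lies in $Y$ with probability $O(q^{-2\deg v})$, and this probability is less than $1$. As $\sum_vq^{-2\deg v}$ converges, conditions (a) and (b) hold with probability at least some $c_0>0$ that does not depend on $\nu$.

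For $\deg v\le h$, we have $\dim\mathcal L(D-v)\le h-\deg v+1$. The image of $\mathcal L(D)$ in the residue field thus has index at most $q^g$, so $F$ reduces into $Y$ with probability $O(q^{-2\deg v})$. Together with Lemma 6.1, this shows that $F$ reduces into $Y$ at some place of degree greater than $\nu$ with probability $O(q^{-\nu}+q^{-h})$.

Taking first $\nu$ and then $h$ large, we find that a proportion of at least $c_0/2$ of the forms is everywhere locally soluble. The proportion of singular forms tends to zero by Lemma 3.1 and Theorem 1.2. The proportion of forms with a rational zero tends to zero by Theorem 1.1. Both statements of the corollary follow. □
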